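\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\eqdef}{\overset{\mbox{\tiny{def}}}{=}}
\newcommand{\Far}{\mathcal{F}}
\newcommand{\Max}{\mathcal{M}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\sn}{\nabla_{\omega}}
\newcommand{\sdv}{\operatorname{div}_{\omega}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
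\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\hV}{\widehat{V}}
\newcommand{\hZ}{\widehat{Z}}
\newcommand{\hth}{\hat{\theta}}
\newcommand{\hka}{\hat{\kappa}}
\newcommand{\Yin}{Y_{\mathrm{in}}}
\newcommand{\sectionrule}{\par\noindent\hrulefill\par\medskip}

\begin{document}

\title[The Maxwell-Born-Infeld system with moving point charges]{The Well-Posedness of the Maxwell-Born-Infeld System with Moving Point Charges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the joint initial value problem for the Maxwell-Born-Infeld field and finitely many point charges in $1+3$ dimensional Minkowski space is locally well-posed, in a class of fields that are smooth in polar coordinates around the charges. The only law of motion imposed is the conservation of the total energy-momentum. There is no smallness assumption, regularization, or renormalization. The bare masses are arbitrary real numbers, and may be zero, as in the original proposal of Born and Infeld. We also solve the field equations for charges in prescribed accelerated motion. In both problems the Faraday tensor is bounded, the potential is Lipschitz continuous at the charges, and the energy and the self-force are finite.
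\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction} \label{S:Intro}

The Maxwell-Born-Infeld (MBI) system \cite{BI} was designed to give point charges a finite energy. Born and Infeld also hoped that the motion of the charges would then follow from the conservation laws, with no mass other than that of the field. In this article, we show that these ideas lead to a locally well-posed initial value problem.

Let $\Gamma_1,\dots,\Gamma_n$ be disjoint timelike curves in Minkowski space, carrying charges $q_i \neq 0$. The field equations are
\begin{align} \label{E:MBI}
\dd \Far = 0, \qquad \dd \Max = \sum_{i=1}^n q_i \, \delta_{\Gamma_i}, \qquad
\Max = \frac{{}^{\star}\Far + I_2 \Far}{(1 + I_1 - I_2^2)^{1/2}}.
\end{align}
Here $\Far$ is the Faraday tensor, $I_1 = \frac12 \Far_{\mu\nu}\Far^{\mu\nu}$ and $I_2 = \frac14 \Far_{\mu\nu}{}^{\star}\Far^{\mu\nu}$ are its invariants, and $\delta_{\Gamma}$ is the current of a unit charge moving along $\Gamma$. We use the conventions of \cite{Speck}, in which Born's constant is $1$. By a \emph{field}, we always mean a two-form with $1 + I_1 - I_2^2 > 0$.

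Let $Q^{\mu\nu}$ be the MBI energy-momentum tensor, let $z_i(t)$ parametrize $\Gamma_i$ by proper time, and let $m_i \in \mathbb{R}$ be the bare masses. In inertial coordinates $y$, the \emph{law of motion} is the distributional identity
\begin{align} \label{E:Conservation}
\partial_{\mu}\Big( Q^{\mu\nu} + \sum_{i=1}^n m_i \int \dot z_i^{\mu} \dot z_i^{\nu} \, \delta\big(y - z_i(t)\big) \, dt \Big) = 0.
\end{align}
Away from the charges, \eqref{E:Conservation} follows from \eqref{E:MBI}. On the worldlines it is an additional condition. The \emph{joint problem} is to solve \eqref{E:MBI} - \eqref{E:Conservation} for both the field and the worldlines.

We call a field \emph{regular} at $\Gamma$ if, in polar coordinates around $\Gamma$, the inertial components of $\Far$ and the two-form $\Max$ are smooth up to radius zero, and the electric flux per unit solid angle does not vanish there (Definition \ref{D:Regular}). Born's static solution is the basic example. Our results are as follows; the precise statements are Theorems \ref{T:Prescribed} and \ref{T:Joint} in Section \ref{S:Main}.

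\begin{quote}
\textbf{Main Results.} For any number of charges and any real bare masses, every admissible data set launches a unique regular solution of the joint problem on a slab $[0,T] \times \mathbb{R}^3$. The solution depends continuously on the data, and its energy and momentum are finite and conserved. Admissible data exist for all choices of charges, distinct positions, and subluminal velocities. If the worldlines are prescribed instead, then \eqref{E:MBI} has a unique local regular solution for all data compatible with them. In both cases, $\Far$ is bounded and has a Lipschitz continuous potential near each charge.
\end{quote}

\begin{remark}
``Admissible'' and ``compatible'' refer to the compatibility conditions that accompany any smooth initial-boundary value problem (Definition \ref{D:Admissible}). They restrict the data only near the charges, and they are necessary for the existence of a regular solution.
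\end{remark}

\begin{remark}
Our results are local in time, and uniqueness is proved within the class of regular solutions. We do not treat collisions. For small perturbations of Born's solution, the lifespan tends to infinity as the perturbation tends to zero, and if $m \geq 0$, then orbital stability holds throughout the lifespan (Corollary \ref{C:Born}).
\end{remark}

\subsection{Comparison with related work}

For the source-free system, local well-posedness for large data follows from the work of Brenier \cite{Brenier} and Serre \cite{Serre}. Speck \cite{Speck} gave another proof and established small-data global existence. The introduction of \cite{Speck} is motivated in part by Kiessling's work on point charges \cite{K2004}, and it records the expectation that the potential of an accelerating charge is Lipschitz continuous. Theorem \ref{T:Prescribed} confirms this.

For sources at rest, there is an extensive elliptic theory; see e.g.\ \cite{BDP}. The motion of the charges was discussed formally by Feenberg \cite{Feenberg}, Pryce \cite{Pryce}, and Dirac \cite{Dirac}. The work closest to ours is that of Chru\'sci\'nski \cite{Chruscinski}. Using formal expansions in Fermi coordinates, he observed that the leading singularity of the electric displacement need not be isotropic, related the acceleration to the first-order term of the electric field, and reduced \eqref{E:Conservation} to equation \eqref{E:Law} below. He also asserted, by appeal to hyperbolicity, that the resulting problems are uniquely solvable, but gave no estimates or proof.

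To our knowledge, no existence theorem has been available for even one accelerating charge. In \cite{K2011}, local well-posedness for prescribed worldlines is taken as an assumption. The survey \cite{Perlick} lists the regularity of the field and the finiteness of the self-force as open questions. Kiessling \cite{K2019} defined the force on a point charge through momentum conservation, under regularity conditions that the MBI field was expected, but not known, to satisfy. Kiessling and Tahvildar-Zadeh \cite{KTZ} report local well-posedness of the joint problem, with nonzero bare masses, for the \emph{linear} Bopp-Land\'e-Thomas-Podolsky field equations. That theory has explicit retarded solutions, for which no MBI analog is known.

We borrow several tools. The variables $(\tau,b,d,v)$ of Section \ref{S:Frame} and their symmetric system in an inertial frame are due to Brenier and Yong \cite{BY}, and the interpretation of strong fields as families of strings comes from \cite{Brenier, BY}. Symmetrizing a system by adding multiples of its divergence constraints is a device that goes back to Godunov's work on magnetohydrodynamics. Conormal estimates at characteristic boundaries were developed in \cite{Rauch, Gues}, and our trace estimate is a first-order version of the hidden regularity estimate of \cite{LLT}. For linear wave equations that are singular along timelike curves, see \cite{Hintz}.

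\subsection{Comments on the analysis}

We work near one charge, in Fermi coordinates $(t,x)$ with $x = r\omega$, and we denote the proper acceleration by $a(t)$.

\subsubsection{The field equations}
The displacement $D$ grows like $r^{-2}$, so the solution leaves every compact subset of state-space. However, the Brenier-Yong variable $U = (\tau,b,d,v)$ has length one, and at a positive charge it tends to $(0,0,\omega,0)$, whatever the motion. We factor $r$ out of the deviation from this profile. The resulting unknown $V$ solves a symmetric hyperbolic system in which the singular operator is linear, skew-symmetric, and independent of the solution. All of the quasilinear terms involve only $\partial_t$, $r\partial_r$, and rotations. This solves the problem with a prescribed worldline, but the estimates lose derivatives with respect to $a$.

\subsubsection{The law of motion}
Let $\alpha(t,\omega) > 0$ be the limit of $r^2 D \cdot \omega$ as $r \to 0$. The law of motion is $m a = \oint \alpha \omega$: each field line pulls on the charge like a string. If $m = 0$, this equation does not contain $a$ at all. To extract $a$ from it, we differentiate $U$ along the field lines, setting $Y = (d \cdot \nabla) U$. Near the charge, $\Yin = Y_d + Y_v$ is an incoming wave, and the time derivative of the law of motion is
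\begin{align} \label{E:LawIntro}
m \dot a + \Big( \oint \alpha \, (\mathrm{Id} - \omega \otimes \omega) \Big) a = \oint \alpha \, \Yin.
\end{align}
The matrix in parentheses is positive definite, so \eqref{E:LawIntro} can be solved for $a$ for every $m$.

\subsubsection{The main estimate}
It remains to show that over a short time, $\Yin$ depends only weakly on $a$, with no loss of derivatives. We show that $Y$ solves two different symmetric systems whose source terms are nonsingular and contain no derivatives of $a$. The sum of the two systems has a nonnegative energy density, and its flux at the charge is exactly $|\Yin|^2$. Together with a Hardy inequality along the field lines, this yields Proposition \ref{P:Trace}. The joint problem is then solved by a contraction argument for $a$.

\subsection{Outline of the article}
\begin{itemize}
\item Section \ref{S:Notation} fixes the notation.
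\item Section \ref{S:Frame} puts the MBI system into symmetric form in an accelerated frame.
\item Section \ref{S:Regular} defines regular fields, computes the force, and derives the system for $V$.
\item Section \ref{S:Prescribed} solves this system for a given acceleration.
\item Section \ref{S:Estimates} contains the estimates that do not lose derivatives.
\item Section \ref{S:Motion} solves the joint problem near one charge.
\item Section \ref{S:Data} defines and constructs admissible data.
\item Section \ref{S:Main} states and proves the main theorems.
\end{itemize}

\section{Notation} \label{S:Notation}
This section lists the conventions that are used in the rest of the article.
\sectionrule

\subsection{Coordinates}
\begin{itemize}
\item $y = (y^0,\underline y)$ are inertial coordinates, and $\Sigma_0 \eqdef \{y^0 = 0\}$.
\item $(t,x)$ are Fermi coordinates around a worldline, $r \eqdef |x|$, and $\omega \eqdef x/r \in S^2$. For a vector $X \in \mathbb{R}^3$, we set $X^{\perp} \eqdef X - (X \cdot \omega)\omega$.
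\item $\nabla, \dv, \curl$ act in $x$, while $\sn, \sdv$ are the operators of the unit sphere.
\item $\oint f \eqdef \int_{S^2} f|_{r=0} \, d\omega$.
\item $\Omega_T \eqdef \{(t,r,\omega) \mid 0 \leq t \leq T, \ 0 \leq r \leq R - \Lambda t\}$, where $R \leq 1 \leq \Lambda$ and $T \leq R/(2\Lambda)$.
\end{itemize}

\subsection{Derivatives and norms}
\begin{itemize}
\item $Z_0 \eqdef \partial_t$ and $Z_4 \eqdef r \partial_r$, while $Z_1,Z_2,Z_3$ are the Lie derivatives along the three rotation vectorfields. $Z_0$ and $Z_4$ commute with all of the $Z_{\mu}$.
\item $Z^I$ is a product of $|I|$ of the $Z_\mu$, and $|f|_k \eqdef \sum_{|I| \leq k} |Z^I f|$ is a pointwise norm. The acceleration is differentiated componentwise, so that $|a|_k = \sum_{j \leq k} |\partial_t^j a|$ if $a = a(t)$.
\item $\|f\|$ is the $L^2(dr \, d\omega)$ norm on a time slice of $\Omega_T$. Thus, $\|rf\|$ is the $L^2(dx)$ norm.
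\item A function is \emph{polar-smooth} if it is smooth in $(t,r,\omega)$ up to $r = 0$. The norms $\|\cdot\|_{C^k}$ refer to these variables, and $\|a\|_{C^k} = \sup |a|_k$ if $a = a(t)$.
\item A function is \emph{conormal} if it is smooth for $r > 0$ and each $|f|_k$ is bounded. It is \emph{flat} if all of its derivatives, including the function itself, vanish on $\{t = 0, \ r > 0\}$.
\item $H^{\infty} \eqdef \bigcap_s H^s$. Constants $C$ never depend on $T$.
\end{itemize}

\subsection{Products} \label{SS:Products}
If we apply $Z^I$ to a smooth function of the unknowns, or to its product with a derivative of an unknown, then we obtain a sum of products of derivatives. If the orders in such a product add up to at most $2\ell + 1$, then at most one factor has order greater than $\ell$, and we bound the others in $L^{\infty}$. We refer to this as the \emph{product rule}.

\section{The MBI System in an Accelerated Frame} \label{S:Frame}
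In this section, we write the source-free equations in Fermi coordinates and symmetrize them. The algebraic identities below hold for fields of any size.
\sectionrule

\subsection{Fermi coordinates}
Let $z(t)$ be a timelike curve parametrized by proper time. Let $e_0 = \dot z, e_1,e_2,e_3$ be a Fermi-Walker frame along it, so that $\dot e_0 = a^j e_j$ and $\dot e_j = a^j e_0$. The function $a(t) \in \mathbb{R}^3$ determines the curve once the initial point and frame are given. In the coordinates $y = z(t) + x^j e_j(t)$, the metric is $-N^2 dt^2 + dx^2$, where $N \eqdef 1 + a(t) \cdot x$.

We decompose $\Far$ into $(E,B)$ and $\Max$ into $(D,H)$ relative to the frame $e_{\mu}$. Away from the charges, \eqref{E:MBI} becomes
\begin{align} \label{E:Maxwell}
\partial_t D = \curl (NH), \qquad \partial_t B = -\curl (NE), \qquad \dv D = \dv B = 0.
\end{align}
Fields correspond bijectively to pairs $(D,B) \in \mathbb{R}^6$. Set
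\begin{align}
h \eqdef \big(1 + |B|^2 + |D|^2 + |D \times B|^2\big)^{1/2}, \qquad
U = (\tau,b,d,v) \eqdef h^{-1}(1,B,D,D \times B).
\end{align}
The constitutive law and the frame components of the energy-momentum tensor are (see \cite{Brenier, Speck})
\begin{gather}
E = d - v \times B, \qquad H = b + v \times D, \label{E:Constitutive} \\
Q^{00} = h - 1, \qquad Q^{0j} = h v^j, \qquad Q^{jk} = \delta^{jk} + h(v^j v^k - b^j b^k - d^j d^k - \tau^2 \delta^{jk}). \label{E:Stress}
\end{gather}
The map $(D,B) \mapsto U$ is a diffeomorphism onto
\[
\mathfrak{M} \eqdef \{ U \in \mathbb{R}^{10} \mid \tau > 0, \ |U| = 1, \ \tau v = d \times b \}.
\]
We denote its differential by $U'$. Note that $v \cdot b = v \cdot d = 0$ on $\mathfrak{M}$.

\subsection{The symmetric form}
Let $\bT \eqdef \partial_t + N v \cdot \nabla$. For $\mathbb{R}^{10}$-valued functions $X = (X_{\tau},X_b,X_d,X_v)$, we define
\begin{align} \label{E:Ldef}
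\cL X \eqdef \bT X - N \begin{pmatrix} \tau \dv X_v \\ b \cdot \nabla X_v - \tau \curl X_d \\ d \cdot \nabla X_v + \tau \curl X_b \\ d \cdot \nabla X_d + b \cdot \nabla X_b + \tau \nabla X_{\tau} \end{pmatrix}.
\end{align}
Thus, $\cL = \partial_t + N A^j(U) \partial_j$, where the matrices $A^j(U)$ are symmetric and linear in $U$. We also define
\begin{align} \label{E:Rdef}
\Xi(a,U) \eqdef \begin{pmatrix} 2\tau \, a \cdot v \\ (a \cdot v) b + (a \cdot b) v - \tau \, a \times d \\ (a \cdot v) d + (a \cdot d) v + \tau \, a \times b \\ (a \cdot v) v + (a \cdot d) d + (a \cdot b) b + (\tau^2 - 1) a \end{pmatrix},
\qquad \cR \eqdef \cL U - \Xi(a,U).
\end{align}

\begin{lemma} \label{L:Symmetric}
For arbitrary smooth $(D,B)$, we have $\cR = U'(\mathfrak{E}_D,\mathfrak{E}_B)$, where
\begin{align} \label{E:Modified}
\mathfrak{E}_D \eqdef \partial_t D - \curl(NH) + N v \dv D, \qquad
\mathfrak{E}_B \eqdef \partial_t B + \curl(NE) + N v \dv B.
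\end{align}
If $\mathfrak{E}_D = \mathfrak{E}_B = 0$, then $\dv D$ and $\dv B$ both solve $\partial_t f + \dv(N v f) = 0$.
\end{lemma}

\begin{proof}
A vector $X$ is tangent to $\mathfrak{M}$ at $U$ if and only if $U \cdot X = 0$ and
\[
\beta(X) \eqdef \tau X_v + X_{\tau} v - X_d \times b - d \times X_b = 0.
\]
Clearly $\bT U$ is tangent. Let $X$ be the column in \eqref{E:Ldef}, evaluated on $U$. Then
\[
U \cdot X = \tau \dv(\tau v - d \times b) + d \cdot \nabla (v \cdot d) + b \cdot \nabla (v \cdot b) = 0.
\]
For any matrix $L$, we have $(Ld) \times b + d \times (Lb) = (\operatorname{tr} L - L^{T})(d \times b)$. Hence,
\[
(d \cdot \nabla v) \times b + d \times (b \cdot \nabla v) = \tau v \dv v - \tfrac12 \tau \nabla |v|^2.
\]
Using also $(\curl b) \times b = b \cdot \nabla b - \frac12 \nabla |b|^2$ and the same identity for $d$, we find that $\beta(X) = \frac12 \tau \nabla |U|^2 = 0$. Next, $U \cdot \Xi = 2\tau \, a \cdot (\tau v - d \times b) = 0$, and $\beta(\Xi) = 0$ follows from
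\[
(a \cdot d) \, v \times b + (a \cdot v) \, b \times d + (a \cdot b) \, d \times v = \det(d,v,b) \, a = -\tau |v|^2 a.
\]
Therefore, $\cR$ is tangent to $\mathfrak{M}$.

The inverse of $U'$ is $X \mapsto \tau^{-1}(X_d - X_{\tau} D, \ X_b - X_{\tau} B)$. It maps $\Xi$ to $(a \times H, -a \times E)$, and it maps $A^j(U)\partial_j U$ to
\[
\big( v \cdot \nabla D + D \dv v - D \cdot \nabla v - \curl b, \ \ v \cdot \nabla B + B \dv v - B \cdot \nabla v + \curl d \big).
\]
By \eqref{E:Constitutive}, this equals $(-\curl H + v \dv D, \ \curl E + v \dv B)$. Since $\nabla N = a$, the first claim follows. For the second, take the divergence of \eqref{E:Modified}.
\end{proof}

\begin{lemma} \label{L:Constraints}
If $\dv D = \dv B = 0$, then
\begin{align} \label{E:AlongLines}
d \cdot \nabla \tau = \tau \dv d, \qquad d \cdot \nabla b = b \cdot \nabla d - \tau \curl v.
\end{align}
\end{lemma}

\begin{proof}
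The first identity is $\dv(d/\tau) = 0$. For the second, we expand $\curl v = \curl(\tau D \times B)$ and obtain $\curl v = B \cdot \nabla(\tau D) - D \cdot \nabla(\tau B)$.
\end{proof}

Away from the charges, we will need only the following standard facts.

\begin{lemma} \label{L:SourceFree}
\textup{(a)} In an inertial frame, the system $\mathfrak{E}_D = \mathfrak{E}_B = 0$ has a local solution in $C^{\infty}([0,T],H^{\infty})$ for all data in $H^{\infty}(\mathbb{R}^3)$, and the solution depends continuously on the data.

\textup{(b)} Consider a solid light cone, truncated by a spacelike hyperplane. Two smooth solutions of the source-free MBI system in the cone that agree on its base agree everywhere in it.
\end{lemma}

\begin{proof}
By Lemma \ref{L:Symmetric}, the system is equivalent to $U'^{T} U' \partial_t (D,B) + U'^{T} A^j U' \partial_j (D,B) = 0$, which is symmetric hyperbolic. Part (a) is thus the classical local theory of such systems \cite{Kato}. This form is available in every inertial frame, so local uniqueness holds across every spacelike hypersurface: at a given point, use the frame in which the tangent plane is horizontal. Part (b) follows by sweeping out the cone with the hyperboloids centered at its vertex.
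\end{proof}

\section{Fields with a Point Singularity} \label{S:Regular}
In this section, we define the class of fields in which we solve the equations, and we compute the force on a charge. We then derive the reduced system, which is our working form of the MBI equations near a worldline.
\sectionrule

\subsection{Regular fields}
The coordinates $(t,r,\omega)$ with $r \geq 0$ replace a neighborhood of $\Gamma$ by a manifold with boundary, the real blow-up of $\Gamma$. Its smooth structure does not depend on the tubular coordinates used. In particular, polar coordinates centered at the moving charge in any inertial frame give the same structure.

\begin{definition} \label{D:Regular}
A field $\Far$ that is smooth off $\Gamma$ is \emph{regular at} $\Gamma$ if its inertial components are polar-smooth, and $\Max$ extends to a smooth two-form on the blow-up whose restriction to each sphere $\{r = 0, \ t = \mathrm{const}\}$ vanishes nowhere.
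\end{definition}

\begin{lemma} \label{L:Regular}
A field is regular at $\Gamma$ if and only if near $\Gamma$,
\begin{align} \label{E:Ansatz}
D = \frac{\omega + r\xi}{r^2 \hth}, \qquad B = r \, \eta \times \omega + r^2 \hka D,
\end{align}
where $\hV \eqdef (\xi,\eta,\hth,\hka)$ is polar-smooth, $\xi$ and $\eta$ are tangent to $S^2$, and $\hth \neq 0$.
\end{lemma}

Before giving the proof, we express $U$ in these variables. The equations are invariant under $\Far \to -\Far$, so \textbf{in all arguments near a single charge, we assume that} $\hth > 0$. We set
\begin{align}
V = (\xi,\eta,\theta,\kappa) \eqdef (\xi,\eta,r\hth,r\hka), \qquad V' \eqdef (\xi,\eta), \qquad V'' \eqdef (\theta,\kappa).
\end{align}
Then \eqref{E:Ansatz} gives
\begin{align} \label{E:Chart}
U = \Psi(\omega,rV) \eqdef \lambda \big( r\theta, \ \ r\kappa(\omega + r\xi) + r^2 \theta \, \eta \times \omega, \ \ \omega + r\xi, \ \ r\eta - r^2 (\xi \cdot \eta)\omega \big),
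\end{align}
where $\lambda > 0$ is determined by $|U| = 1$. The map $\Psi(\omega,W)$ is smooth for all values of $W$, and $(\lambda - 1)/r^2$ is a smooth function of $(r,\omega,V)$. Let $J \eqdef \partial_W \Psi(\omega,rV)$. Where $r\theta > 0$, $J$ is an isomorphism onto the tangent space of $\mathfrak{M}$. At $r = 0$, $U$ and $J$ reduce to
\begin{align}
U_0 \eqdef (0,0,\omega,0), \qquad J_0(\xi,\eta,\theta,\kappa) \eqdef (\theta,\kappa\omega,\xi,\eta).
\end{align}

\begin{proof}[Proof of Lemma \ref{L:Regular}]
Regularity means that $E$, $B$, $r^2 D \cdot \omega$, $rD^{\perp}$, $H \cdot \omega$, and $rH^{\perp}$ are polar-smooth, and that $r^2 D \cdot \omega \neq 0$. These properties follow from \eqref{E:Ansatz}, \eqref{E:Chart}, and \eqref{E:Constitutive}. Conversely, they imply \eqref{E:Ansatz} with $r\eta$ replaced by a polar-smooth tangent field $\zeta$. At $r = 0$, we then have $r^2 H = \hth^{-1}(1 + |\zeta|^2)^{-1/2} \zeta \times \omega$. Hence $\zeta$ vanishes there.
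\end{proof}

Let $\bL \eqdef \partial_r + \xi \cdot \sn$, so that $d \cdot \nabla = \lambda \bL$. For fields of the form \eqref{E:Ansatz}, the constraints $\dv D = \dv B = 0$ are equivalent to
\begin{align} \label{E:PolarConstraints}
\bL \hth = \hth \sdv \xi, \qquad (r\bL + 2)\hka = -r \hth \sdv(\eta \times \omega).
\end{align}
We call $\alpha \eqdef \hth^{-1}|_{r=0}$ the \emph{flux density} of the charge.

\subsection{The force on a charge}

\begin{lemma} \label{L:Force}
Let $\Far$ be regular at $\Gamma$ and satisfy \eqref{E:Maxwell} for $r > 0$. Then
\begin{align} \label{E:Continuity}
\partial_t \alpha + \sdv(\alpha \eta) = 0 \qquad \mbox{at } r = 0,
\end{align}
and \eqref{E:MBI} holds across $\Gamma$ with the constant charge $q = \oint \alpha$. Near $\Gamma$, the field $\Far$ has a Lipschitz continuous potential and $Q^{\mu\nu}$ is locally integrable. Furthermore, \eqref{E:Conservation} holds near $\Gamma$ if and only if
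\begin{align} \label{E:Law}
m a = \oint |\alpha| \, \omega.
\end{align}
\end{lemma}

\begin{proof}
The radial component of the first equation in \eqref{E:Maxwell} is $\partial_t (r^2 D \cdot \omega) = \sdv(r N H \times \omega)$. At $r = 0$, we have $rH^{\perp} = \alpha \, \eta \times \omega$, which gives \eqref{E:Continuity}. On the boundary $\{r = 0\}$, $\Far$ restricts to zero, and a test one-form on Minkowski space restricts to a function of $t$ times $dt$. Stokes' theorem on the blow-up therefore gives \eqref{E:MBI}.

Since $\Far$ restricts to zero on $\{r = 0\}$, the homotopy formula shows that
\[
A_t \eqdef \int_0^1 x^j \Far_{jt}(t,sx) \, ds, \qquad A_k \eqdef \int_0^1 s \, x^j \Far_{jk}(t,sx) \, ds
\]
is a potential. Each component is $r$ times a polar-smooth function, and is therefore Lipschitz.

By \eqref{E:Stress} and \eqref{E:Chart}, $r^2 Q^{\mu\nu}$ is bounded, and as $r \to 0$, we have $r^2 \omega_j Q^{j0} \to 0$ and $r^2 \omega_j Q^{jk} \to -|\alpha| \omega^k$. The tensor $Q$ is divergence-free for $r > 0$. Integrating by parts outside of a shrinking tube, we obtain
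\[
\partial_{\mu} Q^{\mu\nu} = -\int \Big( \oint |\alpha| \, \omega^k \Big) e_k^{\nu} \, \delta\big(y - z(t)\big) \, dt.
\]
The particle term in \eqref{E:Conservation} has the divergence $\int m a^k e_k^{\nu} \, \delta(y - z(t)) \, dt$.
\end{proof}

\subsection{The reduced system}
We now allow $V$ to be arbitrary, with no assumption on $\theta$, and we define $U$ by \eqref{E:Chart}. The \emph{reduced system} is the equation $r^{-1} J^{T} \cR = 0$.

\begin{lemma} \label{L:Reduced}
The reduced system has the form
\begin{gather}
\cA^{\mu}(V) Z_{\mu} V + \cP V = r^{-1} \mathfrak{a} + f(V), \label{E:Reduced} \\
\cP V \eqdef -\big( \partial_r \eta, \ \partial_r \xi + 2r^{-1}\xi, \ 0, \ 0 \big), \qquad \mathfrak{a} \eqdef (0,-a^{\perp},0,0), \notag
\end{gather}
with $\mu$ summed from $0$ to $4$. Here $\cA^{\mu}$ and $f$ are smooth functions of $(r,\omega,a,V)$, and:
\begin{enumerate}
\item[(i)] the $\cA^{\mu}$ are symmetric, and $\cA^0$ is positive definite at $r = 0$;
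\item[(ii)] the diagonal block of $\cA^{\mu} Z_{\mu}$ corresponding to $V''$ is the scalar operator $\partial_t + \eta \cdot \sn$, up to terms whose coefficients vanish at $r = 0$.
\end{enumerate}
In particular, a polar-smooth solution satisfies $2\xi = a^{\perp}$ at $r = 0$.
\end{lemma}

\begin{proof}
Let $SX \eqdef (0,0,X_v,X_d)$. Since $A^j(U_0) = -\omega^j S$, we have
\begin{align} \label{E:Lpolar}
\cL = \partial_t - S \partial_r + \widehat A^j \, r \partial_j,
\end{align}
where $\widehat A^j$ is symmetric and smooth in $(r,\omega,a,V)$. At $r = 0$, it equals $A^j(J_0 V) - (a \cdot \omega)\omega^j S$. Up to smooth terms of order zero, $r\partial_j = \sum_{i=1}^4 c_j^i(\omega) Z_i$. Therefore,
\[
\partial_t U = rJ \partial_t V, \qquad \partial_r U = J(V + Z_4 V), \qquad r\partial_j U = r\partial_j U_0 + r J c_j^i Z_i V + r G_j(r,\omega,V),
\]
with $G_j$ smooth. Moreover, $J^{T} S J = S_0 + r S_1$, where $S_0 V = (\eta,\xi,0,0)$ and $S_1$ is smooth and symmetric. We set $\cA^0 = J^{T} J$ and $\cA^i = c_j^i J^{T} \widehat A^j J - \delta^i_4 S_1$. Modulo a smooth function of $(r,\omega,a,V)$, the remaining terms in $r^{-1} J^{T} \cR$ are
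\[
-S_0(\partial_r + r^{-1}) V + r^{-1} J_0^{T} \big\{ A^j(J_0 V) \, r\partial_j U_0 - \Xi(a,U_0) \big\}.
\]
Since $\curl \omega = 0$, the expression in braces equals $(0,0,\eta,a^{\perp} - \xi)$. This proves \eqref{E:Reduced} and (i).

The $(\tau,b)$ diagonal block of $\widehat A^j$ is $\eta^j \, \mathrm{Id}$ at $r = 0$. Also, the $d$ and $v$ components of $J(0,0,\cdot,\cdot)$ are $O(r)$, so the $V''$ block of $S_1$ is $O(r)$. This proves (ii).
\end{proof}

\begin{remark} \label{R:Tilt}
In Fermi coordinates, a spacelike hyperplane through $z(0)$ is locally a graph $t = \varphi(x)$, with $\varphi(0) = 0$ and $|\nabla \varphi(0)| < 1$. Suppose that we take $t - \varphi(x)$ as the new time variable. Then only $\cA^0$ changes, and since $Z_i \varphi = O(r)$ for $1 \leq i \leq 4$, its new value at $r = 0$ is $\mathrm{Id} + (\partial_r \varphi) S_0 > 0$. Thus, the system keeps the form \eqref{E:Reduced} and the properties (i) - (ii), except that $a$ becomes a polar-smooth function of $(t,r,\omega)$. Section \ref{S:Prescribed} is written in this generality.
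\end{remark}

\section{Local Existence for a Prescribed Worldline} \label{S:Prescribed}
In this section, we solve the reduced system for a given $a$. We use energy estimates for the derivatives $Z^I V$, and we obtain pointwise bounds by integrating in $r$ for $V'$ and in $t$ for $V''$.
\sectionrule

A \emph{formal solution} is a pair $(a^{\flat},V^{\flat})$, polar-smooth near $\{t = r = 0\}$, that satisfies \eqref{E:Reduced} up to a flat error.

\begin{proposition} \label{P:Prescribed}
Let $(a^{\flat},V^{\flat})$ be a formal solution, and let $A > 0$. There exist $R,\Lambda,T_1 > 0$ with the following property. If $T \leq T_1$, $a$ is polar-smooth on $\Omega_T$, $a - a^{\flat}$ is flat, and $\|a\|_{C^{14}} \leq A$, then \eqref{E:Reduced} has a polar-smooth solution $V$ on $\Omega_T$ such that $V - V^{\flat}$ is flat. For $j \geq 8$,
\begin{align} \label{E:LossyBounds}
|V|_j \leq C_j\big(\|a\|_{C^{j+6}}\big), \qquad |\partial_r V|_j \leq C_j\big(\|a\|_{C^{j+9}}\big).
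\end{align}
Two polar-smooth solutions with the same $a$ and the same initial values agree near $\{t = r = 0\}$.
\end{proposition}

Let $K \eqdef 1 + \sup_{t=0} |V^{\flat}|_7$, the supremum being taken over a fixed interval of $r$. We choose $R$ small and then $\Lambda$ large, so that for some $c > 0$,
\begin{align} \label{E:Choices}
\cA^0 \geq c, \qquad \Lambda c \geq |r\cA^4| + 1, \qquad \Lambda \geq |N A^j(U)\omega_j|
\end{align}
whenever $r \leq R$, $|V| \leq K$, and $|a| \leq A$. Since $v = O(r)$, we can also arrange that $\bT t \geq \frac12$ and $|\bT r| \leq \Lambda \, \bT t$. Then the backward trajectories of $\bT$ stay in $\Omega_T$ until they reach $\{t = 0\}$. We will iterate the linear problem
\begin{align} \label{E:Linear}
\cA^{\mu}(\overline V) Z_{\mu} V + \cP V = r^{-1} \mathfrak{a} + f(\overline V), \qquad V - V^{\flat} \mbox{ flat}.
\end{align}

\subsection{Linear analysis}
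For $\epsilon \geq 0$, let $w \eqdef r/(r + \epsilon)$. We define modified derivatives by $\hZ_4 \eqdef Z_4 + w$, and $\hZ_{\mu} \eqdef Z_{\mu}$ for $\mu \leq 3$. The operator $\cP$ is rotation invariant and homogeneous of degree $-1$, and $Z_4 w = w(1-w)$. Therefore,
\begin{align} \label{E:Commutation}
\hZ^I (w \cP X) = w \cP Z^I X.
\end{align}
Except in the next lemma and in the proof of Lemma \ref{L:Linear}, we take $\epsilon = 0$, so that $w = 1$.

\begin{lemma} \label{L:Energy}
Let $\overline V$ be conormal with $|\overline V| \leq K$, and let $(\cA^{\mu}(\overline V) Z_{\mu} + w\cP) X = g$ on $\Omega_T$. Assume that $X$ is conormal if $\epsilon = 0$, and that $rX$ is $H^{\infty}$ in the variables $(t,\log r,\omega)$ if $\epsilon > 0$. Then
\[
\|r w^{-1/2} X(t)\| \leq C \|r w^{-1/2} X(0)\| + C \int_0^t \|r w^{-1/2} g\| \, dt',
\]
where $C$ depends on $\sup(|\overline V|_1 + |a|_1)$, but not on $\epsilon$.
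\end{lemma}

\begin{proof}
Multiply by $r^2 w^{-1} X$ and integrate with respect to $dr \, d\omega$. We have $r^2 X \cdot \cP X = -\partial_r (r^2 X_{\xi} \cdot X_{\eta})$ and $|Z_4 \log w| \leq 1$. There is no contribution from $r = 0$, and by \eqref{E:Choices}, the contribution from $r = R - \Lambda t$ has a favorable sign. Now apply Gronwall's inequality.
\end{proof}

Sobolev's inequality on dyadic shells gives
\begin{align} \label{E:Sobolev}
|V|_j \leq C r^{-3/2} \big\| r|V|_{j+2} \big\|.
\end{align}
Two applications of the next lemma will remove the factor $r^{-3/2}$.

\begin{lemma} \label{L:Gain}
Let $V_0 = V^{\flat}$, and for $1 \leq i \leq n$, let $V_i$ be smooth for $r > 0$ and solve \eqref{E:Linear} with $\overline V = V_{i-1}$. Set $u_j \eqdef \max_{0 \leq i \leq n} |V_i|_j$. Let $(\gamma,\gamma')$ be $(\frac32,\frac12)$ or $(\frac12,0)$, and assume that
\[
u_{j+2} \leq K' r^{-\gamma}, \qquad u_{\ell} \leq K', \qquad j + 2 \leq 2\ell.
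\]
Then $u_j \leq C r^{-\gamma'}$, where $C$ depends on $K'$ and $\|a\|_{C^{j+2}}$, but not on $n$. The two assumptions involving $\ell$ may be replaced by the conormality of $V_0,\dots,V_{n-1}$, if $C$ is allowed to depend on these functions.
\end{lemma}

\begin{proof}
Write $V = V_i$, $\overline V = V_{i-1}$, and $g \eqdef f(\overline V) - \cA^{\mu}(\overline V) Z_{\mu} V$. Then $|g|_{j+1} \leq C r^{-\gamma}$. Here and below, we use the product rule under the first set of assumptions, and linearity in $V$ under the second. By \eqref{E:Commutation}, the first two rows of \eqref{E:Linear} give
\begin{align} \label{E:Radial}
\partial_r Z^I \eta = -\hZ^I g_{\xi}, \qquad \partial_r (r^2 Z^I \xi) = r Z^I a^{\perp} - r^2 \hZ^I g_{\eta}.
\end{align}
For $|I| \leq j+1$, we integrate the first equation inwards from $r = R - \Lambda t \geq R/2$. We integrate the second outwards from $r = 0$, where $r^2 Z^I \xi$ tends to zero. The result is $|V'|_{j+1} \leq C r^{-\gamma'}$.

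By Lemma \ref{L:Reduced}(ii), the last two rows have the form
\begin{align} \label{E:Transport}
(\partial_t + \overline\eta \cdot \sn) V'' = G_1^{\mu}(\overline V) Z_{\mu} V' + r \, G_2^{\mu}(\overline V) Z_{\mu} V'' + G_3(\overline V),
\end{align}
with smooth coefficients. Hence, for $|I| \leq j$,
\[
|(\partial_t + \overline\eta \cdot \sn) Z^I V''| \leq C \big(1 + u_j + |V'|_{j+1} + r u_{j+1}\big) \leq C \big(r^{-\gamma'} + \max_i |V_i''|_j \big).
\]
The vectorfield on the left preserves $r$, and the initial values are bounded. We conclude by applying Gronwall's inequality to $\max_i \sup_{\omega} |V_i''|_j$ for each fixed $r$.
\end{proof}

\begin{lemma} \label{L:Linear}
Let $V_0,\dots,V_{n-1}$ be conormal iterates as in Lemma \ref{L:Gain}, with $|V_{n-1}| \leq K$. Then \eqref{E:Linear} with $\overline V = V_{n-1}$ has a conormal solution $V_n$.
\end{lemma}

\begin{proof}
The difference $X = V_n - V^{\flat}$ must solve $(\cA^{\mu}(\overline V) Z_{\mu} + \cP) X = g$, where $g$ is flat and $rg$ is conormal. For $0 < \epsilon \leq 1$, consider
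\[
(\cA^{\mu}(\overline V) Z_{\mu} + w\cP) X_{\epsilon} = w g, \qquad X_{\epsilon}|_{t=0} = 0.
\]
In the variables $(t,\log r,\omega)$, this is a linear symmetric hyperbolic system for $rX_{\epsilon}$. Its coefficients are bounded together with all of their derivatives, and its source is in $H^{\infty}$. After extending the coefficients and the source across the outer boundary, we obtain a flat $H^{\infty}$ solution from the standard theory on $\mathbb{R} \times S^2$.

We now apply $\hZ^I$ and use \eqref{E:Commutation}. The commutators are bounded by $C|X_{\epsilon}|_{|I|}$, uniformly in $\epsilon$. By Lemma \ref{L:Energy}, each $\|r Z^I X_{\epsilon}\|$ is uniformly bounded. A subsequence therefore converges in $C^{\infty}$ on compact subsets of $\{r > 0\}$ as $\epsilon \to 0$. The limit yields a solution $V_n$ for which every $\|r Z^I V_n\|$ is bounded. By \eqref{E:Sobolev} and two applications of Lemma \ref{L:Gain}, $V_n$ is conormal.
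\end{proof}

\subsection{Proof of Proposition \ref{P:Prescribed}} \ \\
\noindent \emph{Step 1: Uniform bounds.} Suppose that $V_0,\dots,V_n$ are conormal iterates with $u_0 \leq K$ and $u_{\ell} \leq K'$, and let $6 \leq s \leq 2\ell$. We apply $\hZ^I$ to \eqref{E:Linear} for $|I| \leq s$. By \eqref{E:Commutation} and the product rule, the source in the equation for $Z^I V_i$ is bounded by $C(r^{-1} + |V_i|_s + |V_{i-1}|_s)$. Lemma \ref{L:Energy} and Gronwall's inequality then bound $\max_i \|r|V_i|_s\|$. From \eqref{E:Sobolev} and two applications of Lemma \ref{L:Gain}, we obtain
\begin{align} \label{E:Bootstrap}
u_{s-6} \leq C\big(K',\|a\|_{C^s}\big), \qquad \mbox{uniformly in } n.
\end{align}

Take $\ell = 7$ and $s = 14$. As long as $u_7 \leq K$, we have $u_8 \leq C(K,A)$, and hence $u_7 \leq K - 1 + C(K,A) t$. We choose $T_1$ so that $C(K,A) T_1 < 1$. By Lemma \ref{L:Linear}, induction on $n$, and continuity in $t$, all of the iterates exist on $\Omega_T$ and satisfy $u_7 \leq K$. For $j \geq 8$, we use \eqref{E:Bootstrap} inductively with $\ell = j-1$ and $s = j+6$. This gives $u_j \leq C_j(\|a\|_{C^{j+6}})$.

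\medskip
\noindent \emph{Step 2: Convergence and uniqueness.} By Lemma \ref{L:Energy},
\[
\|r(V_{n+1} - V_n)(t)\| \leq C \int_0^t \|r(V_n - V_{n-1})\| \, dt'.
\]
Thus, the iterates converge to a conormal solution $V$ that satisfies the first bound in \eqref{E:LossyBounds}, and $V - V^{\flat}$ is flat. The same estimate proves uniqueness, once $R$ and $\Lambda$ are chosen so that \eqref{E:Choices} holds for both solutions.

\medskip
\noindent \emph{Step 3: Smoothness up to $r = 0$.} Assume that $\partial_r^i Z^I V$ is bounded for all $I$ and all $i \leq p$. Then the function $g = f(V) - \cA^{\mu}(V) Z_{\mu} V$ has the same property. By \eqref{E:Radial},
\[
\partial_r \eta = -g_{\xi}, \qquad \xi(t,r,\omega) = \int_0^1 s \, (a^{\perp} - r g_{\eta})(t,sr,\omega) \, ds.
\]
Since $\partial_r (r \, \cdot) = Z_4 + 1$, it follows that $\partial_r^{p+1} Z^I V'$ is bounded for all $I$. We now apply $\partial_r^{p+1} Z^I$ to \eqref{E:Transport}, with $\overline V = V$, and we use the same identity for the term containing $G_2$. This gives
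\[
|(\partial_t + \eta \cdot \sn) \partial_r^{p+1} Z^I V''| \leq C + C \sum_{|I'| \leq |I|} |\partial_r^{p+1} Z^{I'} V''|.
\]
Gronwall's inequality completes the induction, so $V$ is polar-smooth. For $p = 0$, the argument bounds $|\partial_r V|_j$ in terms of $\sup |V|_{j+3}$, $\|a\|_{C^{j+3}}$, and the initial values. This is the second bound in \eqref{E:LossyBounds}. \hfill $\qed$

\subsection{From the reduced system to the MBI system}
We say that a formal solution is \emph{physical} if $V^{\flat}$ comes from a field of the form \eqref{E:Ansatz}, with $\hV^{\flat}$ polar-smooth and $\hth^{\flat} > 0$, and if $\dv D$ and $\dv B$ vanish on the initial hypersurface. In the setting of Remark \ref{R:Tilt}, these divergences are still those of the original Fermi coordinates.

\begin{proposition} \label{P:Physical}
If the formal solution is physical, then the solution $V$ of Proposition \ref{P:Prescribed} defines through \eqref{E:Ansatz} a regular solution of \eqref{E:Maxwell} on $\Omega_T$, with $\hth > 0$. Moreover,
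\begin{align} \label{E:HatBounds}
|\hV|_j \leq C_j\big(\|a\|_{C^{j+9}}\big), \qquad j \geq 8.
\end{align}
\end{proposition}

\begin{proof}
On the open set where $r\theta > 0$, the pair $(D,B)$ is defined. There, $\cR$ is tangent to $\mathfrak{M}$ by Lemma \ref{L:Symmetric}, and it is normal to $\mathfrak{M}$ by the reduced system. Hence, $\cR = 0$ and $\mathfrak{E}_D = \mathfrak{E}_B = 0$. In particular,
\[
\bT D = D \cdot \nabla (Nv) - D \dv(Nv) + \curl(Nb).
\]
By \eqref{E:Chart}, $v/r$ and $b/r$ are polar-smooth. Thus, $\bT$ is a smooth vectorfield on $\Omega_T$ that is tangent to $\{r = 0\}$. Since $D = (D \cdot \omega)(\omega + r\xi)$, we obtain $\bT(D \cdot \omega) = G_1 \, D \cdot \omega + G_2$, where $G_1$ and $G_2$ are polar-smooth on all of $\Omega_T$. For $\hth = (r^2 D \cdot \omega)^{-1}$, this reads
\[
\bT \hth = -\big(2r^{-1} \bT r + G_1 + r\theta G_2\big) \hth.
\]
The coefficient in parentheses is polar-smooth. This linear equation, with the given initial values, therefore has a positive polar-smooth solution. Along each trajectory in $\{r > 0\}$, that solution equals $\theta/r$ for as long as $\theta > 0$, and hence for all times.

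By Lemma \ref{L:Symmetric}, we now have $\dv D = \dv B = 0$, so \eqref{E:Maxwell} holds. The second equation in \eqref{E:PolarConstraints} can be written as $\bL(r\kappa) = -r^2 \hth \sdv(\eta \times \omega)$. It shows that $\kappa = 0$ at $r = 0$. Therefore, $(\hth,\hka) = \int_0^1 (\partial_r V'')(t,sr,\omega) \, ds$ is polar-smooth, and \eqref{E:HatBounds} follows from \eqref{E:LossyBounds}.
\end{proof}

\begin{remark} \label{R:TwoSided}
By time reversal, the two propositions also apply towards the past. The two halves have the same Taylor series on the initial hypersurface, so together they give a regular solution in a full neighborhood of $z(0)$.
\end{remark}

\section{Energy Estimates without Loss of Derivatives} \label{S:Estimates}
In this section, we estimate the wave that arrives at the charge in terms of the acceleration, with the same number of derivatives on both. Throughout, $t$ is the Fermi time, $a = a(t)$, and $V$ comes from a regular solution of \eqref{E:Maxwell} on a domain $\Omega_T$ on which \eqref{E:Choices} holds.
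\sectionrule

\subsection{Differentiation along the field lines}
We define
\begin{align}
Y \eqdef d \cdot \nabla U, \qquad \Yin \eqdef Y_d + Y_v, \qquad \cX \eqdef \big(\hV, \ Y, \ rZ_1 V, \dots, rZ_4 V\big).
\end{align}
We write $\cG$ for any smooth function of $(r,\omega,a,\cX)$. We write $\cS$ for any affine function of $Z_1 V,\dots,Z_4 V$ whose coefficients are smooth in $(r,\omega,\hV)$. We also introduce a second operator:
\begin{align} \label{E:Lprime}
\cL' X \eqdef \begin{pmatrix} N(d \cdot \nabla X_{\tau} - \tau \dv X_d) \\ N(d \cdot \nabla X_b - b \cdot \nabla X_d + \tau \curl X_v) \\ (\cL X)_v \\ (\cL X)_d \end{pmatrix}.
\end{align}
Let $S'X \eqdef (X_{\tau},X_b,-X_d,-X_v)$. Inspection of \eqref{E:Ldef} and \eqref{E:Lprime} shows that
\begin{align} \label{E:TwoOperators}
\cL = \bT - N S \, d \cdot \nabla + N P^j \partial_j, \qquad
\cL' = S \bT + N S' d \cdot \nabla + N P'^j \partial_j,
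\end{align}
where $P^j$ and $P'^j$ are \emph{symmetric} matrices that are linear in $(\tau,b)$.

\begin{lemma} \label{L:Y}
The following identities hold:
\begin{gather}
(r\bL + 2)\xi = Y_d + r\cS, \qquad (r\bL + 1)\eta = Y_v + r\cS, \qquad r\bL \hth = r\cS, \qquad (r\bL + 2)\hka = r\cS, \label{E:Recover} \\
r \partial_t V = \cG, \label{E:TimeDerivative} \\
\cL Y = \cG, \qquad \cL' Y = \cG, \label{E:Yequations} \\
Y = (0,0,a^{\perp},\eta) \quad \mbox{at } r = 0. \label{E:Yboundary}
\end{gather}
\end{lemma}

\begin{proof}
The first two identities in \eqref{E:Recover} follow by applying $d \cdot \nabla = \lambda \bL$ to \eqref{E:Chart}, since $\bL \omega = \xi$, $\bL r = 1$, and $\bL \lambda = r\cS$. The other two are \eqref{E:PolarConstraints}. By \eqref{E:Recover}, we have $r\cP V = \cG$. Multiplying \eqref{E:Reduced} by $r(\cA^0)^{-1}$ then gives \eqref{E:TimeDerivative}.

By Lemmas \ref{L:Symmetric} and \ref{L:Constraints}, $\cL U = \Xi$ and $\cL' U = S\Xi$. We apply $d \cdot \nabla$ to both equations. This operator annihilates $a(t)$. The $d$ component of $\cL U = \Xi$ gives
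\[
[\bT, d \cdot \nabla] = \big( (a \cdot v) d + \tau \curl(Nb) \big) \cdot \nabla,
\]
and \eqref{E:AlongLines} shows that $d \cdot \nabla(\tau,b)$ is bilinear in $(\tau,b)$ and $\nabla U$. By \eqref{E:TwoOperators}, $\cL Y$ and $\cL' Y$ are therefore sums of components of
\[
Y, \qquad (\tau,b) \otimes \nabla U, \qquad (\tau,b) \otimes \nabla U \otimes \nabla U,
\]
with coefficients that are polynomials in $(x,a,U)$. By \eqref{E:Chart}, both $r^{-2}(\tau,b)$ and $r\nabla U$ are of the form $\cG$. This proves \eqref{E:Yequations}. It also shows that $Y_{\tau}$ and $Y_b$ are $O(r)$. The rest of \eqref{E:Yboundary} follows from \eqref{E:Recover} and the relation $2\xi|_{r=0} = a^{\perp}$.
\end{proof}

\subsection{The energies}
For $k \geq 0$, we define
\begin{gather}
\cE_k(t) \eqdef \big\| |Y|_k \big\| + \sum_{|I| \leq k+1, \ Z^I \neq Z_0^{k+1}} \| r Z^I V \|, \\
\cI_k(t) \eqdef \int_0^t |a|_k^2 \, dt', \qquad \cB_k(t) \eqdef \int_0^t \oint |\Yin|_k^2 \, dt', \\
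K_k \eqdef \sup_{\Omega_T} \big( |a|_{\lfloor k/2 \rfloor + 1} + |\cX|_{\lfloor k/2 \rfloor + 1} \big).
\end{gather}
We omit $Z_0^{k+1} V$ from $\cE_k$ because its equation contains $\partial_t^{k+1} a$. In the next two results, the constants depend only on $k$, $K_k$, $\cE_k(0)$, $R$, and the constant $c$ in \eqref{E:Choices}.

\begin{lemma} \label{L:Hardy}
We have $\big\| |\cX|_k \big\| \leq C(1 + \cE_k)$ and $\big\| r|V|_{k+1} \big\| \leq C(1 + \cE_k + |a|_k)$.
\end{lemma}

\begin{proof}
Let $\chi(r) \in [0,1]$ be a cutoff function equal to $1$ for $r \leq R/4$ and to $0$ for $r \geq R/2$. For a polar-smooth $F$ and $p \in \{0,1,2\}$, integration by parts gives
\[
\int \chi F \cdot (r\bL + p) F \, dr \, d\omega = \big(p - \tfrac12\big) \int \chi |F|^2 \, dr \, d\omega - \tfrac12 \int r(\chi' + \chi \sdv \xi) |F|^2 \, dr \, d\omega.
\]
Since $1 - \chi \leq 4r/R$, we obtain the Hardy inequality
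\begin{align} \label{E:Hardy}
\|F\| \leq C \|(r\bL + p) F\| + C \|rF\|.
\end{align}
We apply $Z^I$ to \eqref{E:Recover} for $|I| \leq k$. Because $r\bL = Z_4 + r\xi \cdot \sn$, every commutator term carries a factor of $r$. By \eqref{E:Hardy} and the product rule,
\[
\big\| |\hV|_k \big\| \leq C \big( 1 + \cE_k + \big\| r|\hV|_k \big\| \big).
\]
The last term can be absorbed, since $\| r|\hV|_k \|^2 \leq \| |\hV|_k \| \, \| r^2 |\hV|_k \| \leq C \| |\hV|_k \| \, \cE_k$. This proves the first bound. The second follows from the first and \eqref{E:TimeDerivative}.
\end{proof}

\begin{proposition} \label{P:Trace}
For every $\epsilon > 0$ and $t \in [0,T]$,
\begin{align} \label{E:Trace}
\cB_k(t) \leq \epsilon \, \cI_k(t) + C_{\epsilon} \Big( 1 + \int_0^t \cI_k \, dt' \Big).
\end{align}
\end{proposition}

\begin{proof}
We abbreviate $M \eqdef 1 + \cE_k + |a|_k$.

\medskip
\noindent \emph{The estimate for $V$.} We apply $\hZ^I$ to \eqref{E:Reduced} for each $Z^I$ in the sum defining $\cE_k$. At most $k$ derivatives fall on $a$. By \eqref{E:Commutation} and the product rule, the source in the equation for $Z^I V$ is bounded by $C(1 + r^{-1}|a|_k + |V|_{k+1})$. Lemmas \ref{L:Energy} and \ref{L:Hardy} then give
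\begin{align} \label{E:Vestimate}
\|r Z^I V(t)\| \leq C + C \int_0^t M \, dt'.
\end{align}

\medskip
\noindent \emph{The estimate for $Y$.} By \eqref{E:TwoOperators} and \eqref{E:Chart},
\[
\cL = \partial_t - S \partial_r + \cdots, \qquad \cL + \cL' = (\mathrm{Id} + S) \partial_t + (S' - S) \partial_r + \cdots,
\]
where the dots stand for operators $r\partial_j$ with symmetric coefficients that are smooth in $(r,\omega,a,V)$. Let $X = Z^I Y$ with $|I| \leq k$, and set $X_{\mathrm{in}} = X_d + X_v$. Since $\hZ^I \partial_r = \partial_r Z^I$, it follows from \eqref{E:Yequations}, the product rule, and Lemma \ref{L:Hardy} that
\[
\|\cL X\| + \|\cL' X\| \leq C M.
\]
If $Z^I$ contains $Z_4$, then $X = 0$ at $r = 0$. In all cases, \eqref{E:Yboundary} shows that $X_{\tau} = X_b = 0$ and $|X_d| \leq C|a|_k$ at $r = 0$. In the energy identity for $\cL$, the outer boundary term has a favorable sign by \eqref{E:Choices}. The term at $r = 0$ is
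\[
-2 \oint X_d \cdot X_v \leq \oint \big( |X_{\mathrm{in}}|^2 + 3|X_d|^2 \big).
\]
Together with \eqref{E:Vestimate}, this yields
\begin{align} \label{E:First}
\cE_k^2(t) \leq C + C \cB_k(t) + C \int_0^t M^2 \, dt'.
\end{align}

\medskip
\noindent \emph{The estimate for the incoming wave.} We have
\begin{align*}
X \cdot (\mathrm{Id} + S) X & = |X_{\tau}|^2 + |X_b|^2 + |X_{\mathrm{in}}|^2, \\
X \cdot (S' - S) X & = |X_{\tau}|^2 + |X_b|^2 - |X_{\mathrm{in}}|^2.
\end{align*}
We multiply $(\cL + \cL') X$ by $2\chi X$, with $\chi$ as in Lemma \ref{L:Hardy}, and integrate. Since $X_{\tau} = X_b = 0$ at $r = 0$,
\[
\frac{d}{dt} \int \chi \, X \cdot (\mathrm{Id} + S) X \, dr \, d\omega + \oint |X_{\mathrm{in}}|^2 \leq C \cE_k M.
\]
The integral being differentiated is nonnegative. Therefore,
\begin{align} \label{E:Second}
\cB_k(t) \leq C + C \int_0^t \cE_k \big( 1 + \cE_k + |a|_k \big) \, dt'.
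\end{align}

Inserting \eqref{E:Second} into \eqref{E:First} and using Gronwall's inequality, we obtain $\cE_k^2 \leq C(1 + \cI_k)$. We then return to \eqref{E:Second} and use $C \cE_k |a|_k \leq \epsilon |a|_k^2 + C_{\epsilon} \cE_k^2$. This proves \eqref{E:Trace}.
\end{proof}

We also need the corresponding estimate for two solutions $(a,V)$ and $(\widetilde a,\widetilde V)$, each expressed in its own Fermi coordinates. We write $\delta$ for differences.

\begin{proposition} \label{P:Difference}
Suppose that $V = \widetilde V$ at $t = 0$. Then for every $\epsilon > 0$,
\begin{align} \label{E:Difference}
\int_0^T \oint |\delta \Yin|^2 \, dt \leq (\epsilon + C_{\epsilon} T) \int_0^T |\delta a|^2 \, dt,
\end{align}
where $C_{\epsilon}$ depends on the two solutions only through $R$, $c$, and their norms $K_2$.
\end{proposition}

\begin{proof}
Let $e \eqdef \|\delta Y\| + \|r \delta V\| + \sum_{i=1}^4 \|r Z_i \delta V\|$. This quantity contains no time derivatives, so $e(0) = 0$. We subtract the equations for the two solutions, keeping the operators of the first solution on the left. Pointwise,
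\[
|\delta \cG| \leq C(|\delta a| + |\delta \cX|), \qquad |\delta(r\cS)| \leq C r \Big( |\delta \hV| + \sum_{i=1}^4 |Z_i \delta V| \Big).
\]
The difference of the operators $r\bL$ contributes terms bounded by $Cr|\delta \xi|$. The proof of Lemma \ref{L:Hardy} thus gives $\|\delta \cX\| \leq Ce$ and $\|r|\delta V|_1\| \leq C(e + |\delta a|)$.

The sources in the equations for $\delta V$ and for $Z_i \delta V$, $1 \leq i \leq 4$, are bounded by $C(r^{-1}|\delta a| + |\delta V|_1)$. The differences of the operators $\cL$ and $\cL'$ involve only the derivatives $r\partial_j$, so $\|\cL \delta Y\| + \|\cL' \delta Y\| \leq C(e + |\delta a|)$. At $r = 0$, we have $\delta Y = (0,0,\delta a^{\perp},\delta \eta)$. With $\cB(t) \eqdef \int_0^t \oint |\delta \Yin|^2 \, dt'$, the proofs of \eqref{E:First} and \eqref{E:Second} now give
\[
e^2(t) \leq C\cB(t) + C\int_0^t (e + |\delta a|)^2 \, dt', \qquad \cB(t) \leq C \int_0^t e \, (e + |\delta a|) \, dt'.
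\]
Hence, $e^2(t) \leq C\int_0^t |\delta a|^2 \, dt'$, and \eqref{E:Difference} follows.
\end{proof}

\section{Local Existence for the Law of Motion} \label{S:Motion}
In this section, we solve the joint problem near one charge. The data are posed on the hyperplane $\{t = 0\}$ of the Fermi coordinates, which is orthogonal to the initial four-velocity.
\sectionrule

\begin{proposition} \label{P:Joint}
Let $m \in \mathbb{R}$, and let $(a^{\flat}(t),V^{\flat})$ be a physical formal solution that satisfies \eqref{E:Law} to infinite order at $t = 0$. Then on some $\Omega_T$, there is a regular solution $(a,V)$ of \eqref{E:Maxwell} and \eqref{E:Law} such that $a - a^{\flat}$ and $V - V^{\flat}$ are flat. Two regular solutions of \eqref{E:Maxwell} and \eqref{E:Law} with the same $V|_{t=0}$ have the same $a$ and $V$ near $\{t = r = 0\}$.
\end{proposition}

\begin{proof}
\emph{Step 1: The iteration map.} For any regular solution of \eqref{E:Maxwell} and any smooth function $F$, equation \eqref{E:Continuity} gives
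\begin{align} \label{E:Moments}
\frac{d}{dt} \oint \alpha F = \oint \alpha \, (\partial_t + \eta \cdot \sn) F.
\end{align}
We take $F = \omega$ and use $\eta = \Yin - a^{\perp}$, which holds at $r = 0$ by \eqref{E:Yboundary}. The result is
\begin{gather}
\frac{d}{dt} \Big( ma - \oint \alpha \omega \Big) = m \dot a + \mathsf{Z} a - \mathsf{F}, \label{E:LawDerivative} \\
\mathsf{Z} \eqdef \oint \alpha \, (\mathrm{Id} - \omega \otimes \omega), \qquad \mathsf{F} \eqdef \oint \alpha \, \Yin. \notag
\end{gather}
By \eqref{E:Continuity}, $\alpha$ has positive upper and lower bounds that depend only on $\alpha|_{t=0}$ and $K_0$. The same is therefore true of the symmetric matrix $\mathsf{Z}$. We define $a_+$ by
\begin{align} \label{E:Map}
m \dot a_+ + \mathsf{Z} a_+ = \mathsf{F}, \qquad m a_+(0) = m a(0).
\end{align}
This is a linear ODE if $m \neq 0$, and it means $a_+ = \mathsf{Z}^{-1} \mathsf{F}$ if $m = 0$.

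Let $A \eqdef 1 + |a^{\flat}|_{23}(0)$, and take $R,\Lambda,T_1$ from Proposition \ref{P:Prescribed}. For $T \leq T_1$, let $\mathfrak{A}$ be the set of smooth $a : [0,T] \to \mathbb{R}^3$ such that $a - a^{\flat}$ is flat and $\|a\|_{C^{23}} \leq A$. For $a \in \mathfrak{A}$, Propositions \ref{P:Prescribed} and \ref{P:Physical} provide a regular solution $V$, and we use it to define $a_+$. Since $V - V^{\flat}$ is flat, so is $ma - \oint \alpha \omega$. By \eqref{E:LawDerivative} and \eqref{E:Map}, $a_+ - a$ is then flat as well. Moreover, if $a_+ = a$, then \eqref{E:Law} holds on $[0,T]$.

\medskip
\noindent \emph{Step 2: The basic inequality.} Let $k \geq 24$. By \eqref{E:LossyBounds} and \eqref{E:HatBounds}, $K_k$ is bounded in terms of $\|a\|_{C^{\lfloor k/2 \rfloor + 10}} \leq \|a\|_{C^{k-2}}$. The number $\cE_k(0)$ is determined by $V^{\flat}$.

We differentiate $\mathsf{Z}$ and $\mathsf{F}$ up to $k$ times using \eqref{E:Moments}. No derivative falls on $\alpha$, and each factor $\eta = \Yin - a^{\perp}$ receives at most $k-1$ derivatives. Hence, the derivatives of $\mathsf{Z}$ and $\mathsf{F}$ of order at most $\lfloor k/2 \rfloor + 1$ are bounded, and
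\[
|\mathsf{Z}|_k^2 + |\mathsf{F}|_k^2 \leq C \Big( 1 + |a|_{k-1}^2 + \oint |\Yin|_k^2 \Big).
\]
Whether or not $m$ vanishes, \eqref{E:Map} and the product rule give $|a_+|_k \leq C(1 + |\mathsf{Z}|_k + |\mathsf{F}|_k)$. Also, $|a|_{k-1}^2(t) \leq C(1 + \cI_k(t))$. Proposition \ref{P:Trace} with a small $\epsilon$ now yields
\begin{align} \label{E:Basic}
\cI_k[a_+](t) \leq \tfrac12 \cI_k[a](t) + C_k \Big( 1 + \int_0^t \cI_k[a] \, dt' \Big),
\end{align}
where $C_k$ depends on $a$ only through a bound for $\|a\|_{C^{k-2}}$. It follows from \eqref{E:Basic} that the bound
\begin{align} \label{E:Invariant}
\cI_k(t) \leq 4C_k e^{4C_k t}, \qquad 0 \leq t \leq T,
\end{align}
passes from $a$ to $a_+$. After enlarging $C_k$, we may assume that $a^{\flat}$ satisfies it.

\medskip
\noindent \emph{Step 3: Bounds for the iterates.} The constant $C_{24}$ is uniform on $\mathfrak{A}$. If $a \in \mathfrak{A}$ satisfies \eqref{E:Invariant} for $k = 24$, then
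\[
\|a_+\|_{C^{23}} \leq A - 1 + \big( T \, \cI_{24}[a_+](T) \big)^{1/2} \leq A,
\]
provided that $T$ is small. Thus, for small $T$, the iterates $a_0 = a^{\flat}$, $a_{i+1} = (a_i)_+$ all belong to $\mathfrak{A}$ and are bounded in $H^{24}(0,T)$. Suppose that they are bounded in $H^{k-1}$ for some $k \geq 25$. Then they are bounded in $C^{k-2}$, so $C_k$ can be chosen independently of $i$, and \eqref{E:Invariant} bounds them in $H^k$. Hence, the iterates are bounded in every $H^k$, on the same interval $[0,T]$.

\medskip
\noindent \emph{Step 4: Contraction.} Consider two solutions as in Proposition \ref{P:Difference}, with $ma(0) = m\widetilde a(0)$. Let $\Phi_t$ and $\widetilde\Phi_t$ be the flows on $S^2$ of $\eta|_{r=0}$ and $\widetilde\eta|_{r=0}$. Their Jacobians are bounded above and below, so Gronwall's inequality gives
\[
\|\delta \Phi_t\|_{L^2(S^2)} \leq C \int_0^t \big( \|\delta \Yin\|_{L^2(S^2)} + |\delta a| \big) \, dt'.
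\]
By \eqref{E:Continuity}, $\oint \alpha F = \oint \alpha|_{t=0} \, (F \circ \Phi_t)$. Therefore,
\[
|\delta \mathsf{Z}| + |\delta \mathsf{F}| \leq C \|\delta \Yin\|_{L^2(S^2)} + C \|\delta \Phi_t\|_{L^2(S^2)}.
\]
Subtracting the equations \eqref{E:Map} and using Proposition \ref{P:Difference}, we find that
\begin{align} \label{E:Contraction}
\int_0^T |\delta a_+|^2 \, dt \leq C \int_0^T \big( |\delta \mathsf{Z}|^2 + |\delta \mathsf{F}|^2 \big) \, dt \leq C(\epsilon + C_{\epsilon} T) \int_0^T |\delta a|^2 \, dt.
\end{align}
The constants are uniform on $\mathfrak{A}$. We choose $\epsilon$ and then $T$ so that $C(\epsilon + C_{\epsilon} T) \leq \frac12$. The iterates then converge in $L^2$, and by Step 3 in $C^{\infty}$, to some $a \in \mathfrak{A}$. By \eqref{E:Contraction}, $a_+ = a$. This proves existence.

For uniqueness, choose $R$ and $\Lambda$ so that \eqref{E:Choices} holds for both solutions. By \eqref{E:Law}, $ma(0) = m\widetilde a(0)$, and by \eqref{E:LawDerivative}, $a_+ = a$ and $\widetilde a_+ = \widetilde a$. Thus, \eqref{E:Contraction} gives $a = \widetilde a$ for small times. Then $V = \widetilde V$ by Proposition \ref{P:Prescribed}.
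\end{proof}

\section{Admissible Initial Data} \label{S:Data}
In this section, we formulate the compatibility conditions and show that they can be met. In particular, the data can be chosen so that the charges are accelerating at the initial time.
\sectionrule

\begin{definition} \label{D:Admissible}
A \emph{data set} consists of distinct points $p_1,\dots,p_n \in \Sigma_0$, future-directed unit timelike vectors $u_i$ at $p_i$, and divergence-free vectorfields $(\mathring D,\mathring B)$ on $\Sigma_0 \setminus \{p_1,\dots,p_n\}$ that are $H^{\infty}$ outside of every neighborhood of these points.

Let $\Gamma_i^{\flat}$ be smooth timelike curves through the $p_i$ with tangents $u_i$. The data are \emph{compatible} with the $\Gamma_i^{\flat}$ if near each $p_i$, they are induced by a field $\Far^{\flat}$ that is regular at $\Gamma_i^{\flat}$, and for which $\dd\Far^{\flat}$ and $\dd\Max^{\flat}$ vanish to infinite order on $\Sigma_0 \setminus \{p_i\}$. The charge $q_i$ is then the flux of $\mathring D$ out of $p_i$.

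The data are \emph{admissible} for the masses $m_i$ if the $\Gamma_i^{\flat}$ and $\Far^{\flat}$ can be chosen so that, in addition, \eqref{E:Law} holds to infinite order at each $p_i$.
\end{definition}

These conditions are necessary. Indeed, given a regular solution for $y^0 \geq 0$, we obtain $\Gamma_i^{\flat}$ and $\Far^{\flat}$ by extending its worldlines and its functions $\hV$ smoothly to the past. Born's solution $D = qx/(4\pi r^3)$, $B = 0$ is admissible for every $m$. Admissibility is preserved if we add smooth divergence-free vectorfields with compact support disjoint from the $p_i$.

Since $\alpha$ is smooth and does not vanish, \eqref{E:Law} implies that $|m||a| < |q|$. The next proposition shows that this is the only restriction on the Taylor series of the worldlines.

\begin{proposition} \label{P:Data}
Let $q_i \neq 0$ and $m_i \in \mathbb{R}$. Let $\Gamma_i^{\flat}$ be smooth timelike curves through distinct points $p_i \in \Sigma_0$, whose accelerations at $p_i$ satisfy $|m_i||a_i| < |q_i|$. Then there is a data set with the charges $q_i$ that is admissible by means of these curves. In particular (take $m_i = 0$), any timelike curves through distinct points admit compatible data.
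\end{proposition}

\begin{proof}
We first work in the Fermi coordinates of one curve, and we may assume that $q > 0$. The map $\zeta \mapsto \oint e^{\zeta \cdot \omega} \omega \big/ \oint e^{\zeta \cdot \omega}$ is a diffeomorphism from $\mathbb{R}^3$ onto the open unit ball. For small $|t|$, there is therefore a smooth $\alpha_*(t,\omega) > 0$ with $\oint \alpha_* = q$ and $\oint \alpha_* \omega = m a(t)$. The pair formed by $\alpha_*$ and $\eta_* \eqdef -\alpha_*^{-1} \sn \Delta_{\omega}^{-1} \partial_t \alpha_*$ solves \eqref{E:Continuity}.

We now solve \eqref{E:Reduced} by a formal power series $\sum_j V_{(j)}(t,\omega) r^j$, with $V_{(0)} = (\frac12 a^{\perp},\eta_*,0,0)$. For any polar-smooth $V$ with this boundary value, $\tau$ and $b$ are $O(r^2)$, while $\nabla v$ and $\curl d$ are bounded. At $r = 0$, we have $v \cdot \nabla d = d \cdot \nabla v = \eta_*$ and $d \cdot \nabla d = a^{\perp}$. Thus, $\cR_{\tau}$ and $\cR_b$ are $O(r^2)$, and $\cR_d$ and $\cR_v$ are $O(r)$. It follows that \eqref{E:Reduced} holds at order $r^{-1}$, and that its last two rows hold at order $r^0$.

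Let $j \geq 1$. At order $r^{j-1}$, the first two rows of \eqref{E:Reduced} express $j\eta_{(j)}$ and $(j+2)\xi_{(j)}$ in terms of lower coefficients. At order $r^j$, the last two rows \eqref{E:Transport} are then linear transport equations on $S^2$ for $V''_{(j)}$. We choose their initial values so that $\hth|_{r=0} = 1/\alpha_*$ and \eqref{E:PolarConstraints} hold at $t = 0$. This determines $V''_{(j)}|_{t=0}$ in terms of lower coefficients.

By Borel's lemma, there is a polar-smooth $V_*$ with this series. At $t = 0$, its $\dv D$ and $\dv B$ are $O(r^{\infty})$. We make them vanish by subtracting $r^{-2} \omega \int_0^r s^2 \dv D \, ds$ from $D$, and likewise for $B$. Starting from the corrected initial values, we compute all time derivatives at $t = 0$ from \eqref{E:Reduced}. They differ from those of $V_*$ by $O(r^{\infty})$, so they are polar-smooth. A second application of Borel's lemma gives a physical formal solution, and Remark \ref{R:TwoSided} gives a regular solution $\Far^{\flat}$ near $p$. At $r = 0$, its $\eta$ agrees with $\eta_*$ to infinite order at $t = 0$. By \eqref{E:Continuity}, the same is true of $\alpha$ and $\alpha_*$. Thus, \eqref{E:Law} holds to infinite order.

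Finally, we restrict these local solutions to $\Sigma_0$. Let $D_C$ be the sum of the Coulomb fields of the charges $q_i$ at $p_i$. In a small annulus around each $p_i$, the fields $D - D_C$ and $B$ are divergence-free and have zero flux, so they are curls. Cutting off the vector potentials joins the local data to $(D_C,0)$.
\end{proof}

\section{Well-Posedness of the MBI System with Point Charges} \label{S:Main}
In this section, we combine the local results and prove the main theorems.
\sectionrule

A \emph{regular solution of \eqref{E:MBI} on $[0,T]$} consists of disjoint smooth timelike curves $\Gamma_i$ crossing the slab $\{0 \leq y^0 \leq T\}$, and a field $\Far$ on the slab that is smooth off the curves, regular at each of them, and satisfies \eqref{E:MBI}. We also require that the inertial components $(D,B)$ belong to $C^{\infty}([0,T],H^{\infty})$ after they are cut off near the curves.

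\begin{theorem}[Prescribed motion] \label{T:Prescribed}
Let $\Gamma_1,\dots,\Gamma_n$ be smooth timelike curves through distinct points of $\Sigma_0$. Every data set that is compatible with them launches a regular solution of \eqref{E:MBI} with these worldlines on some interval $[0,T]$, $T > 0$. The solution is unique on any interval on which it exists. The field $\Far$ is bounded, it has finite energy, and it has a Lipschitz continuous potential near each $\Gamma_i$. The force $\oint |\alpha| \, \omega$ on the $i^{th}$ charge is smooth in time and smaller than $|q_i|$ in magnitude.
\end{theorem}

\begin{proof}
Near $p_i$, we use the time variable of Remark \ref{R:Tilt} that is adapted to $\Sigma_0$. By Lemmas \ref{L:Symmetric} and \ref{L:Regular}, $\Far^{\flat}$ defines a physical formal solution. Propositions \ref{P:Prescribed} and \ref{P:Physical} then give a regular solution on $\{0 \leq y^0 \leq T, \ |\underline y - p_i| \leq 4\rho\}$, for some small $\rho$ and $T \leq \rho/4$.

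Next, we multiply the data by a cutoff function that vanishes near the $p_i$ and equals $1$ outside of the balls of radius $\rho$ around them. We solve $\mathfrak{E}_D = \mathfrak{E}_B = 0$ with these data by Lemma \ref{L:SourceFree}(a), decreasing $T$ if necessary. Since $|v| \leq 1$, Lemma \ref{L:Symmetric} shows that the constraints hold wherever $|\underline y - p_i| > \rho + y^0$ for all $i$. By Lemma \ref{L:SourceFree}(b), this solution agrees with the local one on $\{2\rho \leq |\underline y - p_i| \leq 3\rho\}$. The pieces therefore form a regular solution.

Two solutions with the same data agree for a short time, by Proposition \ref{P:Prescribed} near the charges and by Lemma \ref{L:SourceFree}(b) elsewhere. Applying this fact at the last time up to which they agree, we obtain uniqueness. The remaining statements follow from Definition \ref{D:Regular} and Lemma \ref{L:Force}.
\end{proof}

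We say that a sequence of admissible data sets \emph{converges} if the fields converge in $H^{\infty}$ away from the limiting positions, and if the curves $\Gamma_i^{\flat}$, their frames, and the functions $\hV^{\flat}$ can be chosen to converge in $C^{\infty}$, on fixed domains, to corresponding objects for the limiting data set. Convergence of regular solutions on a slab is defined in the same way.

\begin{theorem}[The joint problem] \label{T:Joint}
Let $m_1,\dots,m_n$ be arbitrary real numbers, and consider a data set that is admissible for them.
\begin{enumerate}
\item[(a)] The data launch a regular solution of \eqref{E:MBI} - \eqref{E:Conservation} on some interval $[0,T]$, $T > 0$. Each $\Gamma_i$ agrees with $\Gamma_i^{\flat}$ to infinite order at $p_i$, and the field has all of the properties listed in Theorem \ref{T:Prescribed}.
\item[(b)] The worldlines and the field are unique among regular solutions, on any interval of existence.
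\item[(c)] The total energy-momentum $\int_{\mathbb{R}^3} Q^{0\nu} \, d\underline y + \sum_i m_i \dot z_i^{\nu}$ is finite and independent of $y^0$.
\item[(d)] Suppose that the solution exists on $[0,T]$, and that a sequence of data sets, admissible for the same masses, converges to its data. Then all but finitely many of the corresponding solutions exist on $[0,T]$, and they converge to the given solution.
\end{enumerate}
\end{theorem}

\begin{proof}
We fix one charge and drop the index $i$. Let $\Pi$ be the hyperplane through $p$ orthogonal to $u$. We will use the following observation. If a point is spacelike separated from $p$, then its solid light cone, truncated by $\Pi$ or by $\Sigma_0$, does not meet any timelike curve through $p$. Consider two solutions of \eqref{E:MBI} near $p$, possibly with different worldlines through $p$. By Lemma \ref{L:SourceFree}(b), they agree on $\Sigma_0 \setminus \{p\}$ near $p$ if and only if they agree on $\Pi \setminus \{p\}$ near $p$.

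\medskip
\noindent \emph{Proof of \textup{(a)}.} By Remarks \ref{R:Tilt} and \ref{R:TwoSided}, there is a regular solution $\Far^1$ of \eqref{E:MBI} in a full neighborhood of $p$, with the worldline $\Gamma^{\flat}$ and with the same Taylor series as $\Far^{\flat}$ on $\Sigma_0$. It therefore satisfies \eqref{E:Law} to infinite order at $p$. In the Fermi coordinates of $\Gamma^{\flat}$, we have $\Pi = \{t = 0\}$, and $\Far^1$ defines a pair $(a^{\flat},V^1)$ to which Proposition \ref{P:Joint} applies. Let $(a,V)$ be the resulting solution for $t \geq 0$.

We extend $(a,V)$ by $(a^{\flat},V^1)$ for $t < 0$. Since the differences are flat, the extension is polar-smooth. It defines a smooth worldline $\Gamma$ and a regular solution $\Far$ of \eqref{E:MBI} near $p$. By Lemma \ref{L:Force}, \eqref{E:Conservation} holds for $y^0 > 0$. Since $\Far = \Far^1$ on $\Pi$, the observation above shows that $\Far$ induces the given data on $\Sigma_0$ near $p$. We join these local solutions to an exterior solution as in the proof of Theorem \ref{T:Prescribed}.

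\medskip
\noindent \emph{Proof of \textup{(b)}.} Consider two solutions with the same data. We extend each worldline smoothly to the past, and we use Remark \ref{R:TwoSided} to extend each field to a regular solution of \eqref{E:MBI} in a neighborhood of $p$. The extended fields agree on $\Pi$ near $p$. If we use the same frame at $p$ for both worldlines, then the two solutions have the same $V|_{t=0}$. By Proposition \ref{P:Joint}, their accelerations, and hence their worldlines, agree for a short time. By Theorem \ref{T:Prescribed}, so do their fields. We now apply this fact at the last time up to which the solutions agree.

\medskip
\noindent \emph{Proof of \textup{(c)}.} The tensor $Q^{\mu\nu}$ is $O(r^{-2})$ near the charges, and it is $O(|D|^2 + |B|^2)$ away from them. It is therefore integrable over each time slice, and we may integrate \eqref{E:Conservation} over $\mathbb{R}^3$.

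\medskip
\noindent \emph{Proof of \textup{(d)}.} In the constructions of Sections \ref{S:Prescribed} and \ref{S:Motion}, the size of the domain, and each $C^j$ norm of the solution, are controlled by finitely many $C^j$ norms of the formal solution and by positive lower bounds for $\hth^{\flat}$ and $1 - |\nabla\varphi(0)|$. Along a convergent sequence, the local solutions therefore exist on a common domain and are bounded in $C^{\infty}$. By the transport equation in Proposition \ref{P:Physical}, their functions $\hth$ have a common positive lower bound. Every subsequential limit is thus a regular solution with the limiting data. By the local uniqueness proved in (b), the whole sequence converges near the charges. By Lemma \ref{L:SourceFree}(a), it also converges in the exterior. This proves (d) for a short time.

Now suppose that convergence holds on $[0,T']$, and let $T'' < T'$. At the time $T''$, we cut off in time the differences between the solutions and their limit. This gives convergent formal solutions on domains whose size depends only on the limiting solution. The preceding argument then extends the convergence past $T''$, by an amount that depends only on the limiting solution on $[0,T]$. Finitely many such steps reach $T$.
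\end{proof}

We close with a consequence for Born's static solution. Let $D_{\mathrm{B}} \eqdef q \underline y/(4\pi|\underline y|^3)$. Let $h_{\mathrm{B}}$ and $U_{\mathrm{B}} = (\tau_{\mathrm{B}},0,d_{\mathrm{B}},0)$ be the quantities associated to $(D_{\mathrm{B}},0)$, and let $m_{\mathrm{B}} \eqdef \int_{\mathbb{R}^3} (h_{\mathrm{B}} - 1) \, d\underline y$ be its field energy.

\begin{corollary} \label{C:Born}
Consider a regular solution of the joint problem with one charge $q$, bare mass $m \geq 0$, position $\underline z$, and total energy $\mathscr{E}$. In the inertial frame, at every time,
\begin{align} \label{E:Orbital}
\frac12 \int_{\mathbb{R}^3} h \, \big| U - U_{\mathrm{B}}(\cdot - \underline z) \big|^2 \, d\underline y + m(\dot z^0 - 1) = \mathscr{E} - m - m_{\mathrm{B}}.
\end{align}
In particular, suppose that the charge is initially at rest at the origin, and that the field data are $(D_{\mathrm{B}},0) + \epsilon(D_1,B_1)$, where $D_1,B_1 \in C_c^{\infty}(\mathbb{R}^3 \setminus \{0\})$ are divergence-free. Then the lifespan tends to infinity as $\epsilon \to 0$, and both terms on the left of \eqref{E:Orbital} are $O(\epsilon^2)$, uniformly throughout the lifespan.
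\end{corollary}

\begin{proof}
We translate so that $\underline z = 0$ at the given time. Since $|U| = |U_{\mathrm{B}}| = 1$ and $h_{\mathrm{B}} = \tau_{\mathrm{B}} + D_{\mathrm{B}} \cdot d_{\mathrm{B}}$, we have
\[
\tfrac12 h |U - U_{\mathrm{B}}|^2 = h - \tau_{\mathrm{B}} - D \cdot d_{\mathrm{B}} = (h - h_{\mathrm{B}}) - (D - D_{\mathrm{B}}) \cdot d_{\mathrm{B}}.
\]
The last term is integrable. Its integral is zero, because $d_{\mathrm{B}}$ is spherically symmetric and $D - D_{\mathrm{B}}$ has zero flux through every sphere centered at the origin. This proves \eqref{E:Orbital}. For the perturbed data, the left-hand side is initially $O(\epsilon^2)$. The remaining claims follow from parts (c) and (d) of Theorem \ref{T:Joint}.
\end{proof}

\end{document}
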